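\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathsf E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Smooth actions of lattices in exotic Euclidean buildings}
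\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cocompact lattice of an irreducible two-dimensional Euclidean building, possibly exotic. We prove that every smooth action of $\Gamma$ on a closed manifold preserves a Riemannian metric. The dimension of the manifold is arbitrary and no invariant measure is assumed. In particular lattices of exotic $\widetilde A_2$-buildings act only through finite groups, and the simple Kazhdan groups of Titz Mite and Witzel act only trivially. The main step is an entropy argument showing that every Gibbs $u$-state of the suspended Cartan flow is totally invariant.
\end{abstract}

\section*{Introduction}

The Zimmer program predicts that a lattice of higher rank acts on a compact manifold only when its linear representations allow it to. The usual way to find invariant measures for such actions is to work in the ambient algebraic group and to use its unipotent subgroups. This paper is about lattices which have no ambient algebraic group. The geometry of a building takes its place.

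Our standing hypotheses are the following.
\begin{enumerate}
\item $X$ is a locally finite thick building of type $\widetilde A_2$, $\widetilde C_2$ or $\widetilde G_2$.
\item $\Gamma$ is a \emph{lattice} of $X$, by which we mean a discrete cocompact subgroup of $\mathrm{Aut}(X)$.
\item $\Gamma$ acts by $C^\infty$ diffeomorphisms on a closed manifold $M$.
\end{enumerate}
By Tits' classification, irreducible Euclidean buildings of dimension at least three come from algebraic groups. In dimension two there are infinitely many others which have lattices (see \cite[\S1.3]{BCL}). They are called \emph{exotic}, and their full automorphism group may be discrete.

Let $\F$ be the space of parametrized apartments, or \emph{flats}, of $X$. The translation group $A\simeq\Z^2$ of the model apartment acts on the compact space $Z=\Gamma\backslash(\F\times M)$. This \emph{suspended Cartan flow} is the analogue of the geodesic flow tangent to a foliated bundle, and $M$ is its transverse direction. We have two aims: to show that the action on $M$ is isometric, and to describe the measures on $Z$ which are responsible for this.

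\paragraph{Isometric actions --} Zimmer conjectured that smooth measure-preserving actions of higher rank $p$-adic lattices factor through compact groups, in every dimension. We prove the corresponding statement for lattices of exotic buildings, without the invariant measure.

\begin{maintheorem}\label{thmA}
Let $\Gamma$ be a lattice of a locally finite thick building of type $\widetilde A_2$, $\widetilde C_2$ or $\widetilde G_2$. Then every action of $\Gamma$ by $C^\infty$ diffeomorphisms on a closed manifold preserves a smooth Riemannian metric.
\end{maintheorem}

\begin{maincoro}\label{corB}
Assume moreover that $X$ is exotic of type $\widetilde A_2$, or that $\Gamma$ is not residually finite. Then every homomorphism $\Gamma\to\mathrm{Diff}^\infty(M)$, with $M$ closed, has finite image. If $\Gamma$ is simple, it is trivial.
\end{maincoro}

The last assertion applies to the simple $\widetilde C_2$-lattices of Titz Mite and Witzel \cite{TW,LW}.

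For lattices in real Lie groups, Brown, Fisher and Hurtado \cite{BFH} proved Zimmer's conjecture in many cases; see also \cite{BDZ,ABZ}. Gonen Cohen \cite{GC} adapted their method to $C^1$ actions of $p$-adic lattices in dimension below the rank, and asked what happens in arbitrary dimension. Lee and Miller \cite{LM} recently proved the measure-preserving $p$-adic conjecture. The results on $p$-adic lattices rest on cocycle superrigidity for the ambient group.

For exotic lattices, the results we know of are those valid for all Kazhdan groups. They concern the circle \cite{Na}, measure-preserving actions on surfaces, and measure-preserving actions with a measurable invariant metric \cite{LM}. To our knowledge it was open, for each exotic lattice and each $d\geq2$, whether it acts faithfully on some closed $d$-manifold. The linear version of this problem was solved in type $\widetilde A_2$ by Bader, Caprace and L\'ecureux \cite{BCL}, and Corollary \ref{corB} extends their theorem from real linear groups to diffeomorphism groups. For a general exotic lattice of type $\widetilde C_2$ or $\widetilde G_2$, Theorem \ref{thmA} reduces finiteness to the linear problem, which we do not address.

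\paragraph{Total invariance of Gibbs $u$-states --} From now on we assume that $\Gamma$ preserves types, which holds for a subgroup of finite index. The space $\F$ carries a natural counting measure $\omega$. A \emph{Gibbs $u$-state} is an $A$-invariant probability measure on $Z$ under which a flat is uniformly distributed, given the transverse coordinate and the restriction of the flat to a Weyl sector (see \S\ref{secarcs}). Such measures always exist. A measure is \emph{totally invariant} if it is a product $\omega\otimes\nu$, where $\nu$ is a $\Gamma$-invariant probability measure on $M$.

\begin{maintheorem}\label{thmC}
Every Gibbs $u$-state of the suspended Cartan flow is totally invariant, and its transverse Lyapunov exponents vanish. In particular $\Gamma$ preserves a probability measure on $M$.
\end{maintheorem}

Our starting point is an argument of Alvarez and Yang \cite[Theorem D]{AY} for transversally conformal foliations with negatively curved leaves. They compare the entropies of the foliated geodesic flow and of its inverse. If a Gibbs $u$-state has no transverse contraction, the comparison forces it to be a Gibbs $s$-state too, hence totally invariant. This belongs to the family of invariance principles \cite{Le,AV}, whose higher rank form, due to Brown, Rodriguez Hertz and Wang \cite{BRHW}, is the source of the dimension bounds in \cite{BFH}.

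In arbitrary dimension we cannot exclude contraction in advance. So we use a form of the entropy comparison which tolerates it: the future of the transverse coordinate, observed with an exponentially small error, says almost nothing about how the flat branched in the past (Proposition \ref{propentropy}). We then \emph{fold} the flat along a wall, which moves this branching from the past to the future. Folding is harmless in the transverse direction if it preserves the Oseledets splittings of all jet bundles. This in turn holds because a profinite group of tree automorphisms has no continuous real representation with infinite image. Invariance thus spreads from each direction of the apartment to the next.

Several ingredients have known models. The space of flats, its measure and the use of Hopf's argument come from \cite{BCL}. Folding is a geometric substitute for the commutators in the high entropy method of Einsiedler and Katok \cite{EK}. Proposition \ref{propsections} is modelled on the proofs of superrigidity \cite{Zi,BCL}. The averaging of \S\ref{secaveraging} follows the plan of \cite{BFH}.

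\paragraph{From growth to metrics --} The action has \emph{subexponential growth of derivatives} if $\log\max_x\|D_x\gamma\|=o(|\gamma|)$, where $|\gamma|$ is the word length. In \cite{BFH} an invariant metric is derived from this and strong property (T), which $\widetilde A_2$-lattices have by \cite{LSW}. To treat the three types together we use the following variant, proved in the Appendix by the method of Fisher and Margulis \cite{FM}. A related criterion is \cite[Theorem 1.4]{LM}.

\begin{maintheorem}\label{thmD}
A $C^\infty$ action of a discrete Kazhdan group on a closed manifold, with subexponential growth of derivatives, preserves a smooth Riemannian metric.
\end{maintheorem}

\paragraph{Outline of the work --} Section \ref{secprelim} collects what we need about flats, measures and exponents. Section \ref{secfold} describes folding and derives a criterion for invariance. Section \ref{secprop} contains the main technical result, Theorem \ref{thmE}. In Section \ref{secend} we deduce Theorems \ref{thmA} and \ref{thmC} and Corollary \ref{corB}. The Appendix proves Theorem \ref{thmD}.

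\section{Preliminaries}\label{secprelim}

\subsection{Flats}

\paragraph{Notations and definitions --} Let $\Sigma$ be the Coxeter complex of $X$, seen as a Euclidean plane whose origin is a special vertex. Let $W$ be the group generated by the reflections in its walls, and $A\subset W$ the group of translations.

The unit normals to the walls are called \emph{directions}. There are $2n$ of them, with $n\in\{3,4,6\}$, and two are \emph{adjacent} if their angle is $\pi/n$. A \emph{root of direction $\alpha$} is a half-plane $\{\la\alpha,\cdot\ra\leq t\}$ bounded by a wall. We write $R_\alpha$ for the one with $t=0$, and $s_\alpha$ for the reflection in $\partial R_\alpha$. Since $s_\alpha$ preserves $A$, this lattice contains positive multiples of $\alpha$, and $A_\alpha=A\cap\alpha^\perp$ is infinite cyclic.

A nonempty set of chambers of $\Sigma$ is \emph{convex} if it is an intersection of roots. A wall \emph{cuts} it if it has chambers on both sides of that wall. A \emph{flat} is a map $F$ from the chambers of $\Sigma$ to those of $X$ which preserves the Weyl distance. The space $\F$ of flats has the topology of pointwise convergence. We use two standard facts.
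\begin{itemize}
\item A map defined on a set of chambers of $\Sigma$ and preserving the Weyl distance extends to a flat \cite[Theorem 5.73]{AB}. The extension is unique on the convex hull.
\item Each wall $\Pi$ has a number $q_\Pi\geq2$ such that flats send the panels of $\Pi$ to panels with $q_\Pi+1$ chambers. It depends only on the $W$-orbit of $\Pi$ (see \cite[\S2]{Pa}).
\end{itemize}

\paragraph{Counting extensions --} Let $C$ be convex, and let $c\notin C$ be adjacent to a chamber of $C$ across a wall $\Pi$. Then $\Pi$ is the only wall which cuts $\conv(C\cup\{c\})$ and not $C$. The restriction $F|C$ of a flat extends to this hull in $q_\Pi$ ways, one for each admissible image of $c$. Say that a convex set $C'\supset C$ is \emph{finite over $C$} if only finitely many walls cut $C'$ and not $C$. By induction, the number of extensions of $F|C$ to $C'$ is then
\begin{equation}\label{eqcount}
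\prod_{\Pi\text{ cuts }C'\text{ and not }C}q_\Pi .
\end{equation}
So the flats which agree with $F$ on $C$ carry a probability measure $\omega_{F|C}$ which is uniform on each of these finite sets of extensions. For a function $f$ on $\F\times M$ we set
$$\E_Cf(F,x)=\int f(G,x)\,d\omega_{F|C}(G).$$

\begin{lemma}\label{lemindep}
Let $C\subset C_1\cap C_2$ be three convex sets, and suppose that every wall cutting both $C_1$ and $C_2$ cuts $C$. Then $G|C_2$ has the same law under $\omega_{F|C_1}$ and under $\omega_{F|C}$.
\end{lemma}

\begin{proof}
We may assume that $C_2$ is finite over $C$. The walls which cut $\conv(C_1\cup C_2)$ and not $C_1$ are exactly those which cut $C_2$ and not $C$. Restriction to $C_2$ maps the extensions of $F|C_1$ to this hull injectively to the extensions of $F|C$ to $C_2$. By \eqref{eqcount} it is a bijection.
\end{proof}

We record three consequences.
\begin{enumerate}
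\item[(P1)] If $f$ depends on $F$ only through a finite set of chambers $D$, so does $\E_Cf$ for some finite set $C_0\subset C$. Indeed, fix $c\in C$ and choose a finite convex $C_0$, with $c\in C_0\subset C$, which is cut by every wall cutting both $C$ and $\conv(D\cup\{c\})$. The lemma, applied with $C_2=\conv(C_0\cup D)$, gives $\E_{C'}f=\E_{C_0}f$ whenever $C_0\subset C'\subset C$. In particular $\E_C$ preserves continuity.
\item[(P2)] If $C\subset C'$ then $\E_C\E_{C'}=\E_C$. This is clear when $C'$ is finite over $C$, and (P1) reduces the general case to that one.
\item[(P3)] Under the hypotheses of the lemma, $\E_{C_1}\E_{C_2}=\E_C\E_{C_2}=\E_C$.
\end{enumerate}

Let $\omega$ be the measure on $\F$ which gives to a nonempty cylinder $\{F:F|C=F_0|C\}$, with $C$ finite and convex, a mass proportional to $\prod_{\Pi\text{ cuts }C}q_\Pi^{-1}$. It is invariant under $\Gamma$ and under precomposition by $W$. We normalize it so that $\Gamma\backslash\F$ has mass one.

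\subsection{Uniform measures}

\paragraph{The suspension --} An element $a\in A$ acts on $\F\times M$ by $(F,x)\mapsto(F(\cdot+a),x)$. This commutes with the diagonal action of $\Gamma$. We identify functions on $Z$ with $\Gamma$-invariant functions on $\F\times M$, and probability measures on $Z$ with $\Gamma$-invariant Radon measures on $\F\times M$. Probabilities, expectations and entropies are integrals over $Z$.

Conditioning is done on $\F\times M$, with respect to $\Gamma$-invariant $\sigma$-algebras which determine $F(c)$ for some chamber $c$. Let $w\geq0$ be a finitely supported function on the chambers of $X$ whose $\Gamma$-translates sum to $1$. Then $\int_Zf\,d\mu=\int_{\F\times M}w(F(c))f\,d\mu$ for every $c$. Hence conditional expectations and entropies obey the usual rules, even if $\Gamma$ has torsion.

\paragraph{Invariance in a direction --} A probability measure $\mu$ on $Z$ is \emph{$C$-uniform} if $\int\E_Cf\,d\mu=\int f\,d\mu$ for all $f\in C^0(Z)$. Equivalently, the law of $F$ given $(F|C,x)$ is $\omega_{F|C}$. By (P2), $\mu$ is then $C'$-uniform for every $C'\supset C$.

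We call $\mu$ \emph{$\alpha$-uniform} if it is $R$-uniform for all roots $R$ of direction $\alpha$. In that case a measurable map on $\F\times M$ is \emph{$\alpha$-invariant} if, for each such $R$, it is almost everywhere a function of $(F|R,x)$.

\begin{lemma}[Hopf's argument]\label{lemhopf}
Let $\mu$ be $A$-invariant and $\alpha$-uniform, and let $a\in A\setminus A_\alpha$. Every bounded $a$-invariant function $h$ on $Z$ is $\alpha$-invariant.
\end{lemma}

\begin{proof}
Let $R$ have direction $\alpha$. The number $\|h-\E_{R+ka}h\|_{L^1}$ does not depend on $k\in\Z$, and it tends to $0$ when $R+ka$ increases to $\Sigma$.
\end{proof}

\begin{lemma}\label{lemconst}
A measurable function $h$ on $(\F,\omega)$ which is invariant in all directions is almost everywhere constant.
\end{lemma}

\begin{proof}
We may assume $h$ bounded. Fix a chamber $c$ and exhaust $\Sigma$ by convex sets $C_0=\{c\}\subset C_1\subset\cdots$, where only one wall cuts $C_i$ and not $C_{i-1}$. This wall bounds a root $R_i\supset C_{i-1}$. Starting from $F_0=F$, draw $F_i$ according to $\omega_{F_{i-1}|R_i}$. Then $F_i$ has law $\omega$ and $h(F_i)=h(F)$. By Lemma \ref{lemindep}, given $F$, the restriction $F_i|C_i$ is uniform among the extensions of $F|C_0$. Approximating $h$ in $L^1_{\rm loc}$ by functions of $F|C_i$, we get $h(F)=h_c(F(c))$ for some function $h_c$.

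If $c,c'$ are adjacent, then $h_c(d)=h_{c'}(d')$ for all distinct chambers $d,d'$ in a panel of the corresponding type. By thickness $h_c$ is constant on such panels. This holds for every type, so $h_c$ is constant.
\end{proof}

\subsection{Lyapunov exponents}

\paragraph{Transverse exponents --} Choose Riemannian metrics $g_d$ on $M$, indexed by the chambers $d$ of $X$, with $g_{\gamma d}=\gamma_*g_d$. Their distances are denoted by $\dist_d$. Likewise every $\Gamma$-equivariant vector bundle $E$ over $M$ gets an equivariant family of norms $|\cdot|_d$. By cocompactness, comparisons between chambers at bounded distance involve uniform constants.

Let $\Delta(d,d',x)$ be the logarithm of the bi-Lipschitz constant between $g_d$ and $g_{d'}$ on $T_xM$. For an $a$-invariant measure $\mu$ put
$$\lambda(a,\mu)=\lim_{k\to\infty}\frac1k\int_Z\Delta(F(c),F(c+ka),x)\,d\mu .$$
This does not depend on the chamber $c$, and it vanishes exactly when all transverse exponents of $a$ do. By subadditivity the limit is an infimum, so $\lambda(a,\cdot)$ is affine and upper semicontinuous. If $\mu$ is $A$-invariant, then $\lambda(\cdot,\mu)$ is a seminorm on $A$.

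\paragraph{Oseledets' splitting --} Let $\mu$ be $A$-invariant and $b\in A$. For almost every $(F,x)$, the fibre $E_x$ is the direct sum of the subspaces on which $\frac1k\log|v|_{F(c+kb)}$ tends to a given number $\chi$ as $k\to\pm\infty$. Let $\Theta_b^E(F,x)$ be the endomorphism equal to $\chi$ on each of them. An \emph{invariant section} of a bundle is a measurable, $\Gamma$-equivariant and $A$-invariant map sending $(F,x)$ to the fibre over $x$. Thus $\Theta^E_b$ is an invariant section of $\mathrm{End}(E)$.

\paragraph{Jets --} Let $\mathfrak m_x$ be the ideal of smooth germs vanishing at $x$, and let $\DD^N$ be the bundle with fibres $(\mathfrak m_x/\mathfrak m_x^{N+1})^*$. It has an invariant filtration with quotients $\mathrm{Sym}^iTM$, $1\leq i\leq N$, whose first term is $TM$.

For $y$ near $x$ let $\xi_d(x,y)\in T_xM$ be the normal coordinate of $y$ for $g_d$. Let $j_d(x,y)\in\DD^N_x$ be the functional which evaluates at $y$ the Taylor polynomial of order $N$ of a germ, in these coordinates. For $d,d'$ at bounded distance, Taylor's formula gives
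\begin{equation}\label{eqjets}
|j_d(x,y)-j_{d'}(x,y)|_d=O\big(\dist_d(x,y)^{N+1}\big),\qquad
|j_d(x,y)-\xi_d(x,y)|_d=O\big(\dist_d(x,y)^2\big).
\end{equation}

\begin{defi}
Let $\mu$ be $A$-invariant and $\beta$-uniform.
\begin{itemize}
\item The direction $\beta$ is \emph{good} if every $A_\beta$-invariant measurable function on $Z$ is $\beta$-invariant.
\item It is \emph{rigid} if $\Theta_b^{\DD^N}$ is $\beta$-invariant for all $N\geq1$ and all positive multiples $b\in A$ of $\beta$.
\end{itemize}
In particular both words include $\beta$-uniformity.
\end{defi}

\section{Folding}\label{secfold}

In this section $\beta$ and $\delta$ are adjacent directions, $s=s_\beta$ and $\theta=s(\delta)$. The measure $\mu$ is $A$-invariant and $\beta$-uniform. We denote by $\J$ the $\sigma$-algebra of $A_\delta$-invariant subsets of $Z$. It is preserved by $A$.

\subsection{The three flats}\label{secthree}

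\paragraph{The picture --} The directions $\beta,\delta,\dots,\theta$ are $n$ consecutive directions. Since $n\geq3$ we have $\la\delta,\beta\ra>0>\la\theta,\beta\ra$ and $\theta\neq\pm\delta$. The cone $K=R_\theta\cap R_\delta$ is the union of the Weyl sector $K^-=R_\theta\cap R_\beta$ and of $sK^-$. Let $c_0$ be the chamber of $K^-$ at the origin.

Take $e\in2A_\delta$ with $\la\beta,e\ra>0$ and write $e=u+b$, where $u=(e+se)/2$ and $b=(e-se)/2$. Then $u\in A_\beta$, the vector $b\in A$ is a positive multiple of $\beta$, and $u-b\in A_\theta$. By choosing $e$ we can make $b$ as long as we like. If $\beta$ points east and $u$ south, the two sides of $K$ run southwest and southeast. For $m\geq1$ we will follow the horizontal row of chambers
$$c_{m,k}=c_0+mu+kb\subset K,\qquad 0\leq k\leq m.$$
It starts in $R_\beta$ and ends at $c_0+me$, next to the wall $\partial R_\delta$.

\paragraph{The coupling --} Draw $(F,x)$ according to $\mu$. Then draw $F'$ according to $\omega_{F|R_\beta}$, conditioned on $F'(sc_0)\neq F(sc_0)$. Let $\PP$ be the law of $(F,F',x)$. As $\mu$ is $\beta$-uniform, $\PP$ is symmetric in $F$ and $F'$. So $(F',x)$ also has law $\mu$. Define the \emph{folded flat} by
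$$F''=F\circ s\ \text{ on }R_\beta,\qquad F''=F'\ \text{ on }R_{-\beta}.$$

\begin{lemma}\label{lemfold}
The map $F''$ is a flat, and the following hold.
\begin{enumerate}
\item Given $F|R_\theta$, the restriction $F'|K$ is independent of $(F,x)$.
\item The pair $(F|R_\theta,F'|K)$ determines $F''|R_\delta$.
\item Given this pair, $F|(R_\theta-b)$ and $F''|(R_\delta+b)$ determine each other. They lie in sets of extensions, of $F|R_\theta$ and $F''|R_\delta$ respectively, which have the same cardinality.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c\subset R_{-\beta}$ has a panel on $\partial R_\beta$, then $\conv(R_\beta\cup\{c\})$ does not depend on $c$. So $F'(c)\neq F(c)$ for every such $c$. Hence $F''$ sends minimal galleries to non-stammering galleries of the same reduced type, and it is a flat.

A wall which does not cut $K^-$ has an equation $\la\alpha,\cdot\ra=t$, with $t\geq0$ and $\alpha$ among $\beta,\delta,\dots,\theta$. It does not cut $R_\beta$ if $\alpha=\beta$, and it does not cut $K$ otherwise. By Lemma \ref{lemindep}, given $(F,x)$, the restriction $F'|K$ is uniform among the extensions of $F|K^-$ which differ from $F$ at $sc_0$. This law depends only on $F|K$, which proves Item 1.

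For Item 2, note that $R_\delta\cap R_{-\beta}\subset K$ and $s(R_\delta\cap R_\beta)\subset R_\theta$.

For Item 3, choose a chamber $c\subset R_\beta\cap(R_\delta+b)$ with a panel on $\partial(R_\delta+b)$. Then $R_\delta+b=\conv(R_\delta\cup\{c\})$ and $R_\theta-b=\conv(R_\theta\cup\{sc\})$. So both restrictions are equivalent to the chamber $F''(c)=F(sc)$. The cardinalities agree by \eqref{eqcount}, as $s$ exchanges the walls involved.
\end{proof}

\subsection{A criterion for invariance}

\begin{proposition}\label{propcrit}
Suppose that for every $e$ as above and every $\eta>0$ there are arbitrarily large $m$ with the following property. There are a $\sigma$-algebra $\HH$ on $\F\times M$, containing $\J$ and determining $F|R_\theta$, and an $\HH$-measurable set $Y=Y(F,x)\subset M$ containing $x$, both $\Gamma$-equivariant, such that
\begin{enumerate}
\item[(a)] the law of $F|(R_\theta-b)$ given $\HH$ is, on average, within $\eta$ of the uniform law in total variation;
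\item[(b)] with $\PP$-probability at least $1-\eta$, the diameter of $Y$ for $\dist_{F'(c_0+me)}$ is at most $\eta$.
\end{enumerate}
Then $\delta$ is good.
\end{proposition}

In our applications $Y$ is a point or an atom of a finite partition.

\begin{proof}
Write $\E=\E_{R_\delta}$. Let $h$ be bounded and $\J$-measurable. Let $f$ be a function on $Z$ which depends on $F$ only through a finite set of chambers $D$, and which is Lipschitz in $x$ for $\dist_{F(c_0)}$. Such functions are dense in $C^0(Z)$. We claim that
$$I=\int_Zh\,(f-\E f)\,d\mu=0.$$

Choose $e$ so that $D\subset R_\delta+b$, and let $f_m$ be the composition of $f$ with the translation $me$. This translation preserves $\mu$, $h$ and $R_\delta$. So $I$ is the expectation of $h(F',x)\,(f_m-\E f_m)(F',x)$. By Lemma \ref{lemhopf}, $h(F',x)=h(F,x)$ almost surely. By (P1), for large $m$ the functions $f_m$ and $\E f_m$ involve only chambers of $R_{-\beta}$, where $F'=F''$. Therefore
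$$I=\int h(F,x)\,(f_m-\E f_m)(F'',x)\,d\PP .$$

Put $\hat f(G)=\inf_{y\in Y}f_m(G,y)$. For large $m$, every flat $G$ which agrees with $F''$ on $R_\delta$ satisfies $G(c_0+me)=F'(c_0+me)$. By (b), replacing $f_m(\cdot,x)$ by $\hat f$ therefore changes the last integral by $O(\eta)$.

Now condition on $\HH$ and $F'|K$. This fixes $h(F,x)$, the function $\hat f$ and $F''|R_\delta$. By (a) and Lemma \ref{lemfold}, the conditional law of $F''|(R_\delta+b)$ is on average within $\eta$ of the uniform one. Since $\hat f(G)$ depends only on $G|(R_\delta+b)$, we obtain $I=O(\eta)$, with a constant depending only on $f$ and $h$. The claim follows.

Taking $h=1$ shows that $\mu$ is $R_\delta$-uniform. Then $\E$ is a conditional expectation, and the claim gives $\E h=h$ for every $h$. As $A$ preserves $\mu$ and $\J$, the same holds for the translates of $R_\delta$, and so for all roots of direction $\delta$.
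\end{proof}

\begin{coro}\label{corgen}
If $\mu$ is both $\beta$-uniform and $\theta$-uniform, then $\delta$ is good.
\end{coro}

\begin{proof}
Take $Y=\{x\}$ and let $\HH$ be generated by $(F|R_\theta,x)$. It contains $\J$ modulo null sets by Lemma \ref{lemhopf}.
\end{proof}

In type $\widetilde A_2$ the next statement is contained in \cite{BCL}.

\begin{coro}\label{corerg}
For every direction $\delta$, the group $A_\delta$ is ergodic on $(\Gamma\backslash\F,\omega)$.
\end{coro}

\begin{proof}
Take for $M$ a point. An $A_\delta$-invariant function is invariant in the directions $\pm\delta$ by Corollary \ref{corgen}, and in the others by Lemma \ref{lemhopf}. Apply Lemma \ref{lemconst}.
\end{proof}

\section{Propagation of invariance}\label{secprop}

This section is devoted to the following result, which is the core of the paper.

\begin{maintheorem}\label{thmE}
Let $\mu$ be an $A$-invariant probability measure on $Z$ which projects to $\omega$. Assume that some direction is rigid. Then $\mu$ is totally invariant and $\lambda(\cdot,\mu)=0$.
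\end{maintheorem}

\subsection{Total invariance: proof of Theorem \ref{thmE}}

\paragraph{The three ingredients --} We keep the notation of \S\ref{secthree}, and $\mu$ is always $A$-invariant. The proofs of the next three propositions are postponed to the following subsections. The first one is the entropy comparison.

\begin{proposition}\label{propentropy}
Assume that $\mu$ projects to $\omega$, and fix $e$ and $\eta>0$. There is $\eps>0$ such that the following holds for arbitrarily large $m$. There is an equivariant family $(\mathcal P_d)$ of finite Borel partitions of $M$, with atoms of $\dist_d$-diameter at most $e^{-\eps m}$, such that condition {\rm(a)} holds for the $\sigma$-algebra $\HH$ generated by $\J$, $F|R_\theta$ and the atoms $\mathcal P_{F(c_{m,k})}(x)$, $0\leq k\leq m$.
\end{proposition}

The second one says that points which stay close along $F$ also stay close along $F'$.

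\begin{proposition}\label{proptransfer}
Assume that $\beta$ is rigid, and fix $e$ and $\eps,\eta>0$. For all large $m$ the following holds with $\PP$-probability at least $1-\eta$. Every $y\in M$ with $\dist_{F(c_{m,k})}(x,y)\leq e^{-\eps m}$ for $0\leq k\leq m$ satisfies $\dist_{F'(c_{m,m})}(x,y)\leq e^{-\eps m/2}$.
\end{proposition}

The third one is where we use that the branching of $X$ is totally disconnected.

\begin{proposition}\label{propsections}
If $\beta$ is good, every invariant section of an equivariant vector bundle over $M$ is $\beta$-invariant. In particular $\beta$ is rigid.
\end{proposition}

\paragraph{Proof of Theorem \ref{thmE} --} Let $\beta$ be rigid and $\delta$ adjacent to it. Given $e$ and $\eta$, take $\eps$, $m$ and $\HH$ from Proposition \ref{propentropy}, and let $Y$ be the intersection of the $m+1$ atoms which appear there. For large $m$, Proposition \ref{proptransfer} gives condition (b). So $\delta$ is good by Proposition \ref{propcrit}, and rigid by Proposition \ref{propsections}. Going around the circle of directions, we find that they are all good.

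Disintegrate $\mu$ over $\omega$ into probability measures $\nu_F$ on $M$. Since $\mu$ is $R$-uniform for every root $R$, the measure $\nu_F$ depends only on $F|R$. By Lemma \ref{lemconst} it is almost everywhere equal to some $\nu$. Hence $\mu=\omega\otimes\nu$, and $\nu$ is $\Gamma$-invariant.

Let $b\in A$ be a multiple of a direction $\alpha$. By Proposition \ref{propsections} the section $\Theta_b^{TM}$ is invariant in all directions. By Lemma \ref{lemconst} it is a function of $x$ alone. But $F\mapsto F\circ s_\alpha$ preserves $\omega$ and reverses $b$, so
$$\Theta_b^{TM}(F\circ s_\alpha,x)=-\Theta_b^{TM}(F,x).$$
Thus $\Theta_b^{TM}=0$ and $\lambda(b,\mu)=0$. These vectors $b$ span the plane, so $\lambda(\cdot,\mu)=0$.\hfill$\square$

\subsection{Proof of Proposition \ref{propentropy}}

\paragraph{The past and the future --} Let $\A_j$ be generated by $\J$ and $F|(R_\theta+jb)$. This sequence decreases with $j$, and $\A_{-1}$ is obtained from $\A_0$ by adding $T=F|(R_\theta-b)$. If $h$ is bounded and $\J$-measurable, its expectation given $F$ is $A_\delta$-invariant, hence constant by Corollary \ref{corerg}. Since $\mu$ projects to $\omega$, it follows that $T$ is exactly uniform given $\A_0$.

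Fix a large even integer $\ell_0$ and put $r=e^{-\ell_0}$. For one chamber $d$ in each $\Gamma$-orbit, take a Voronoi partition of a maximal $r/2$-separated set for $\dist_d$, and refine it by its images under the finite stabilizer of $d$. This gives an equivariant family $(\mathcal P_d)$. Its atoms have diameter at most $r$, there are $O(r^{-\dim M})$ of them, and a set of diameter $O(r)$ meets $O(1)$ of them.

Put $Q_k=\mathcal P_{F(c_0+kb)}(x)$, and let $Q_{[k,k')}$ denote the list $Q_k,\dots,Q_{k'-1}$. The chamber $F(c_0+kb)$ is $\A_j$-measurable for $k\geq j$, and translation by $b$ shifts both indices by one. For $j\geq0$ define the conditional entropies
$$G(j,\ell)=H(Q_{[0,\ell)}\mid\A_{-j}),\qquad h(\ell)=G(0,\ell).$$
Given $\A_0$ and $Q_k$, with $k\geq0$, the atom $Q_{k+1}$ takes a bounded number of values. Hence $h(\ell_0)\leq C_1\ell_0$, where $C_1$ does not depend on $\ell_0$.

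\paragraph{Comparing entropies --} By the chain rule and invariance,
$$h(2\ell)\leq h(\ell)+H(Q_{[\ell,2\ell)}\mid\A_0)=h(\ell)+G(\ell,\ell).$$
So the information which $\ell$ steps of the past of the flat bring about $Q_{[0,\ell)}$ satisfies
\begin{equation}\label{eqentropy}
G(0,\ell)-G(\ell,\ell)\leq2\ell\left(\frac{h(\ell)}{\ell}-\frac{h(2\ell)}{2\ell}\right).
\end{equation}
Let $J$ be an integer with $4C_1/J\leq\eta^2$. The brackets in \eqref{eqentropy}, for $\ell=2^i\ell_0$ and $0\leq i<J$, form a telescoping sum bounded by $C_1$. Choose such an $\ell$ whose bracket is at most $C_1/J$. As $G(j,\ell)$ decreases with $j$, there is $m\in[\ell/2,\ell)$ with
$$G(m,\ell)-G(m+1,\ell)\leq4C_1/J\leq\eta^2 .$$

\paragraph{Conclusion --} By invariance, the left-hand side is the mutual information of $T$ and $Q_{[m,m+\ell)}$ given $\A_0$. The same bound holds for the shorter list $Q_m,\dots,Q_{2m}$. By Pinsker's inequality, the law of $T$ given $\A_0$ and this list is on average within $\eta$ of the uniform law.

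The translation $m(u-b)$ preserves $\J$, $R_\theta$ and $R_\theta-b$, and it carries $c_0+(m+k)b$ to $c_{m,k}$. This gives (a). Finally $m\geq\ell_0/2$ is as large as we wish, and $r\leq e^{-\eps m}$ with $\eps=2^{-J}$.\hfill$\square$

\subsection{Proof of Proposition \ref{proptransfer}}

\paragraph{Choice of constants --} Let $L$ be such that $g_{F(c)}$ and $g_{F(c+b)}$ are $e^L$-bi-Lipschitz for all $F$ and $c$. Choose $N$ with $(N+1)\eps/2>L+\eps$, and put $\eps'=\eps/8$. We work in the bundle $\DD^N$. Since $\beta$ is rigid, $(F,x)$ and $(F',x)$ almost surely have the same Oseledets spaces $E_\chi$, with the same exponents. Let $\pi_\chi$ be the associated projections and
$$\pi=\sum_{|\chi|\leq L}\pi_\chi .$$
Tangent vectors grow at rate at most $L$ in both time directions, so $\pi$ is the identity on $T_xM\subset\DD^N_x$.

An index $k$ will refer to the chamber $F(c_{m,k})$, and a prime to the flat $F'$. For $k=0$ the two chambers coincide. By Oseledets' theorem and invariance under $mu$, there is $\kappa$, independent of $m$, such that with probability at least $1-\eta$
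$$\kappa^{-1}e^{(\chi-\eps')k}|v|_0\leq|v|_k\leq\kappa e^{(\chi+\eps')k}|v|_0,\qquad|\pi_\chi w|_k\leq\kappa e^{\eps'k}|w|_k$$
for all $k\geq0$, $v\in E_\chi$ and $w\in\DD^N_x$, and the same holds with primes. Below, $C$ denotes constants independent of $m$. On this event, for $0\leq i,k\leq m$,
\begin{equation}\label{eqproj}
|\pi w|'_k\leq Ce^{L|k-i|+3\eps'm}\min(|w|_i,|w|'_i).
\end{equation}

\paragraph{The induction --} Let $y$ be as in the statement and put $r_k=\dist'_k(x,y)$. We show by induction that $r_k\leq e^{-\eps m/2}$ for $0\leq k\leq m$. This is true for $k=0$. Assume it for all $i<k$, so that $r_k\leq e^Le^{-\eps m/2}$.

Write $v_i=j_i(x,y)$ and $v_i'=j'_i(x,y)$. Since $v_0=v'_0$,
$$v_k'=v_k-\sum_{i<k}(v_{i+1}-v_i)+\sum_{i<k}(v'_{i+1}-v'_i).$$
By \eqref{eqjets} we have $|v_k|_k\leq Ce^{-\eps m}$, and each difference has norm at most $Ce^{-(N+1)\eps m/2}$ at its own chamber. By \eqref{eqproj} and the choice of $N$,
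$$|\pi v'_k|'_k\leq Ce^{3\eps'm}\big(e^{-\eps m}+me^{Lm-(N+1)\eps m/2}\big)\leq Ce^{(3\eps'-\eps)m}.$$
The tangent vector $\xi=\xi'_k(x,y)$ is fixed by $\pi$, and $|v_k'-\xi|'_k\leq Cr_k^2$. Hence
$$r_k\leq C|\pi\xi|'_k\leq C|\pi v_k'|'_k+Ce^{3\eps'm}r_k^2\leq Ce^{-5\eps m/8}.$$
For large $m$ this is at most $e^{-\eps m/2}$, which completes the induction.\hfill$\square$

\subsection{Proof of Proposition \ref{propsections}}

\paragraph{A space of functions on a tree --} Let $\sigma$ be an invariant section of $E$, and let $b\in A$ be a positive multiple of $\beta$. The extensions of $F|R_\beta$ to the roots $R_\beta+kb$, $k\geq0$, are the vertices of a rooted tree. Its boundary $\Omega_F$ is the set of flats agreeing with $F$ on $R_\beta$, and $\omega_{F|R_\beta}$ is the uniform measure on it. By \eqref{eqcount} these trees are all isomorphic to one regular rooted tree. Let $\Omega$ be the boundary of that tree and $U$ its profinite automorphism group.

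Let $V(F,x)\subset L^0(\Omega_F)$ be the finite-dimensional space of the functions
$$G\mapsto\varphi(\sigma(G,x)),\qquad\varphi\in E_x^*.$$
It depends only on $(F|R_\beta,x)$. Transport the pair $(V(F,x),F)$ to $\Omega$ by a tree isomorphism, and let $z(F,x)$ be its class modulo $U$. Closed subsets of $L^0(\Omega)$ form a standard Borel space, and $U$ is compact. So $z$ is a measurable map to a countably separated space. It is $\Gamma$-invariant and $A_\beta$-invariant, because $\sigma$ is an invariant section and $A_\beta$ preserves the roots $R_\beta+kb$.

\paragraph{No small subgroups --} Since $\beta$ is good, for almost every $(F,x)$ we have $z(G,x)=z(F,x)$ for almost every $G\in\Omega_F$. So the stabilizer $U_V$ of $V=V(F,x)$ in the automorphism group of the tree has an orbit of full measure. This stabilizer is compact, hence transitive on $\Omega_F$.

The profinite group $U_V$ acts continuously on the finite-dimensional real space $V$. As $\mathrm{GL}(V)$ has no small subgroups, an open subgroup acts trivially. That subgroup has finitely many orbits in $\Omega_F$. They are closed, hence open, and the functions in $V$ are almost everywhere constant on each of them. Thus $\sigma(\cdot,x)$ agrees almost everywhere on $\Omega_F$ with a locally constant map.

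Draw $(F,x)$ according to $\mu$, and $G$ according to $\omega_{F|(R_\beta+kb)}$. We have shown that the probability that $\sigma(G,x)=\sigma(F,x)$ tends to $1$ as $k\to+\infty$. By $A$-invariance it does not depend on $k\in\Z$. So it equals $1$, and $\sigma$ is $\beta$-invariant.\hfill$\square$

\section{Gibbs $u$-states and growth of derivatives}\label{secend}

\subsection{Proof of Theorem \ref{thmC}}\label{secarcs}

An \emph{arc} is a set $S$ of at most $n$ consecutive directions. Put $C_S=\bigcap_{\alpha\in S}R_\alpha$, and $C_\emptyset=\Sigma$. A measure is \emph{$S$-uniform} if it is $(C_S+a)$-uniform for all $a\in A$. It is then $S'$-uniform for every arc $S'\subset S$, and $\alpha$-uniform for every $\alpha\in S$. A \emph{Gibbs $u$-state} is an $A$-invariant measure which is $S$-uniform for an arc with $|S|=n$. In that case $C_S$ is a Weyl sector.

If $|S|=n-1$, the two directions which extend $S$ are opposite, say $\pm\beta$. Then $S=\{\alpha:\la\alpha,a\ra>0\}$ for a generator $a$ of $A_\beta$.

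\begin{lemma}\label{lemproj}
An $A$-invariant measure $\mu$ which is $S$-uniform, with $|S|=n-1$, projects to $\omega$.
\end{lemma}

\begin{proof}
Let $f$ be a function on $\Gamma\backslash\F$ depending only on $F|D$, with $D$ finite and convex. Let $B$ be the set of flats whose forward Birkhoff averages under $a$ converge to $\int f\,d\omega$. It has full $\omega$-measure by Corollary \ref{corerg}. Membership in $B$ depends only on the restriction to $D_\infty=\conv\bigcup_{k\geq0}(D+ka)$.

Let $C$ be a translate of $C_S$ containing $D$. Only finitely many walls cut both $C$ and $D_\infty$. Choose a finite convex $C_0$, with $D\subset C_0\subset C$, which is cut by all of them. Lemma \ref{lemindep}, applied to $C_0$, $C$ and $\conv(C_0\cup D_\infty)$, gives $\omega_{F|C}(B)=\omega_{F|C_0}(B)=1$ for every $F$. So $B$ has full $\mu$-measure, and $\int f\,d\mu=\int f\,d\omega$.
\end{proof}

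Now let $\mu$ be a Gibbs $u$-state. It projects to $\omega$ by Lemma \ref{lemproj}. The two ends of its arc are of the form $\beta$ and $\theta=s_\beta(\delta)$, with $\delta$ adjacent to $\beta$. By Corollary \ref{corgen} the direction $\delta$ is good, and by Proposition \ref{propsections} it is rigid. Theorem \ref{thmE} applies. Gibbs $u$-states exist by $n$ applications of Lemma \ref{lemaver} below, starting from any $A$-invariant measure. This proves Theorem \ref{thmC}.\hfill$\square$

\subsection{Subexponential growth}\label{secaveraging}

\paragraph{Averaging --} We can enlarge an arc while keeping the exponent along one wall.

\begin{lemma}\label{lemaver}
Let $\mu$ be $A$-invariant and $S$-uniform. Let $S'=S\cup\{\beta\}$ be an arc and $a\in A_\beta$. There is an $A$-invariant $S'$-uniform measure $\mu'$ with $\lambda(a,\mu')\geq\lambda(a,\mu)$.
\end{lemma}

\begin{proof}
Define $\mu_1$ by $\int f\,d\mu_1=\int\E_{R_\beta}f\,d\mu$. It is $a$-invariant. Computing along a row of chambers of $R_\beta$, we see that $\lambda(a,\mu_1)=\lambda(a,\mu)$.

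A wall which does not cut $C_{S'}$ has an equation $\la\alpha,\cdot\ra=t$, with $\alpha\in S'$ and $t\geq0$. So it fails to cut $C_S$ or fails to cut $R_\beta$. By (P3), $\E_{C_S}\E_{R_\beta}=\E_{C_{S'}}$. Hence $\int f\,d\mu_1=\int\E_{C_{S'}}f\,d\mu$, and $\mu_1$ is $C_{S'}$-uniform.

Each $A$-translate of $\mu_1$ is uniform for a translate of $C_{S'}$. Average them over a F\o lner sequence, placed so that these cones eventually lie in any given translate of $C_{S'}$. A limit $\mu'$ is $A$-invariant, and it is $S'$-uniform by (P1). The inequality follows from upper semicontinuity.
\end{proof}

\paragraph{A degenerate case --} The averaging may stop one step short of a Gibbs $u$-state. The next lemma covers that case.

\begin{lemma}\label{lemdegen}
Let $\mu$ be $A$-invariant and $\alpha$-uniform. If $\lambda(a,\mu)=0$ for some $a\in A\setminus A_\alpha$, then $\alpha$ is rigid.
\end{lemma}

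\begin{proof}
The exponents of $a$ vanish on $TM$, hence on the quotients of the filtration of $\DD^N$, hence on $\DD^N$. Let $b\in A$ be a positive multiple of $\alpha$, and choose $b'\in b+\Z a$ with $\la\alpha,b'\ra<0$. By $A$-invariance, the logarithmic distortion between the norms of $\DD^N_x$ at $F(c+kb)$ and at $F(c+kb')$ is $o(k)$ in probability. So, almost surely, every vector has the same forward growth rate along $b$ and along $b'$.

Let $R$ be a root of direction $\alpha$. The chambers $c+kb'$ and $c-kb$ lie in $R$ for large $k$. So both the forward and the backward growth rates along $b$ are functions of $(F|R,x)$. Together they determine $\Theta_b^{\DD^N}$.
\end{proof}

\begin{proposition}\label{propgrowth}
The action of $\Gamma$ on $M$ has subexponential growth of derivatives.
\end{proposition}

\begin{proof}
For $a\in A$ put $\Lambda(a)=\lim\frac1k\max_Z\Delta(F(c),F(c+ka),x)$. Any two chambers of $X$ lie within bounded distance of a pair $F(c),F(c+a)$, and $\Gamma$ is quasi-isometric to $X$. By the triangle inequality for $\Delta$, it suffices to show that $\Lambda$ vanishes on $A$.

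Suppose that $\Lambda(a)>0$. For a continuous subadditive sequence on a compact space, the growth rate of the maxima is the supremum of the growth rates of the integrals against invariant measures \cite{Sc}. So some $a$-invariant measure has $\lambda(a,\cdot)>0$. Averaging over $A$ gives an $A$-invariant measure whose seminorm $\lambda$ is not zero.

Among the $A$-invariant $S$-uniform measures with $\lambda(\cdot,\mu)\neq0$, take one with $|S|$ maximal. By Theorem \ref{thmC}, $|S|<n$. By Lemma \ref{lemaver}, $\lambda(\cdot,\mu)$ vanishes on $A_\beta$ for every $\beta$ which extends $S$. If $|S|\leq n-2$, two such directions are not parallel, which forces $\lambda(\cdot,\mu)=0$. Hence $|S|=n-1$. Then $\mu$ projects to $\omega$ by Lemma \ref{lemproj}, and every $\alpha\in S$ is rigid by Lemma \ref{lemdegen}. This contradicts Theorem \ref{thmE}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA} and Corollary \ref{corB}}

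Oppenheim proved that a discrete group acting properly and cocompactly on a thick Euclidean building of dimension at least two has property (T) \cite[Theorem 1.1]{Op}. By Proposition \ref{propgrowth} and Theorem \ref{thmD}, the type-preserving subgroup of $\Gamma$ preserves a smooth metric. This metric has finitely many $\Gamma$-translates, and their sum is $\Gamma$-invariant. This proves Theorem \ref{thmA}.

The image of $\Gamma$ therefore lies in the isometry group of a closed manifold, which is a compact Lie group. So the image is linear, and residually finite by Malcev's theorem. If $X$ is exotic of type $\widetilde A_2$, every finite-dimensional linear representation of $\Gamma$ has finite image \cite[Theorem 1.1]{BCL}. If $\Gamma$ is not residually finite, the kernel of the action is nontrivial, and every nontrivial normal subgroup of a lattice of $X$ has finite index \cite{LW}. A simple lattice is infinite and so has no nontrivial finite quotient. This proves Corollary \ref{corB}.\hfill$\square$

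\section{Appendix. Invariant metrics for Kazhdan groups}

Here $\Gamma$ is any discrete Kazhdan group, with a finite symmetric generating set $\mathcal S$. For an affine action on a Hilbert space we write $\disp(v)=\max_{\gamma\in\mathcal S}\|\gamma v-v\|$.

\subsection{Almost isometric representations}

The following is a case of the results of \cite{FM}. We recall the proof.

\begin{lemma}\label{lemFM}
There are $\eta>0$ and a finitely supported probability measure $p$ on $\Gamma$ with the following property. If $\rho$ is a representation on a Hilbert space with $\|\rho(\gamma)\|\leq1+\eta$ for $\gamma\in\mathcal S$, then $\disp(\rho(p)v)\leq\frac12\disp(v)$ for all $v$.
\end{lemma}

\begin{proof}
By property (T), affine isometric actions on Hilbert spaces have fixed points, and the lazy random walk has a uniform spectral gap \cite{BHV}. So a large power $p$ of that walk divides $\disp$ by $4$ in every such action.

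If no $\eta$ works, there are $\rho_j$ and $v_j$ with $\|\rho_j(\gamma)\|\leq1+1/j$ on $\mathcal S$, $\disp(v_j)=1$ and $\disp(\rho_j(p)v_j)>\frac12$. The affine actions $w\mapsto\rho_j(\gamma)(w+v_j)-v_j$ have an ultralimit, which is isometric. In it $\disp(0)=1$ and $\disp(p\cdot0)\geq\frac12$, a contradiction.
\end{proof}

For such a representation, $\rho(p)^jv$ converges to an invariant vector at speed $O(2^{-j})$.

\subsection{Proof of Theorem \ref{thmD}}

\paragraph{Almost invariant norms --} Let $E$ be the bundle of $r$-jets of symmetric $2$-tensors. It has an invariant filtration whose $r+1$ quotients are tensor bundles. Expand a word of length $k$ as a product of block triangular matrices. We get $O(k^r)$ terms, each a product of at most $r$ bounded off-diagonal blocks and at most $r+1$ diagonal blocks of subwords. So the action on $E$ has subexponential growth too. For $t>0$ the formula
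$$\|\xi\|_t=\sup_{\gamma\in\Gamma}e^{-t|\gamma|}|\gamma\xi|$$
then defines a continuous family of norms, which the generators distort by at most $e^t$.

To a norm with unit ball $B$ associate the scalar product $\frac1{\mathrm{vol}(B)}\int_B\varphi\psi$ on the dual space; this is the Binet--Legendre construction \cite{MT}. It commutes with linear isomorphisms. In dimension $q$, it takes $e^t$-equivalent norms to $e^{(q+1)t}$-equivalent Euclidean norms. So $E$ has continuous Euclidean structures which the generators distort as little as we wish. The same holds for the line bundle of densities.

Integrating the squared norm of the $r$-jet against such a density gives an equivalent Hilbert norm on the Sobolev space $H^r$ of symmetric $2$-tensors, for which the generators have norm at most $1+\eta$.

\paragraph{Conclusion --} Let $g_0$ be a smooth metric and $g_j=\rho(p)^jg_0$. By Lemma \ref{lemFM}, $g_j$ converges in every $H^r$, at speed $O(2^{-j})$, to an invariant tensor $g$. So $g$ is smooth and $\|g-g_j\|_{C^0}=O(2^{-j})$. On the other hand $g_j$ is an average of images of $g_0$ under words of length $O(j)$. By subexponential growth, $g_j\geq e^{-o(j)}g_0$. Taking $j$ large shows that $g$ is positive definite.\hfill$\square$

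\begin{thebibliography}{BRHW}

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem[AY]{AY} S. Alvarez and J. Yang, Physical measures for the geodesic flow tangent to a transversally conformal foliation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

\bibitem[ABZ]{ABZ} J. An, A. Brown and Z. Zhang, Zimmer's conjecture for non-split semisimple Lie groups, arXiv:2411.13858.

\bibitem[AV]{AV} A. Avila and M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, \emph{Invent. Math.} 181 (2010).

\bibitem[BCL]{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

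\bibitem[BDZ]{BDZ} A. Brown, D. Damjanovi\'c and Z. Zhang, $C^1$ actions on manifolds by lattices in Lie groups, \emph{Compos. Math.} 158 (2022).

\bibitem[BFH]{BFH} A. Brown, D. Fisher and S. Hurtado, Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T), \emph{Ann. of Math.} 196 (2022).

\bibitem[BRHW]{BRHW} A. Brown, F. Rodriguez Hertz and Z. Wang, Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds, \emph{Ann. of Math.} 196 (2022).

\bibitem[EK]{EK} M. Einsiedler and A. Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups, \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem[FM]{FM} D. Fisher and G. Margulis, Almost isometric actions, property (T), and local rigidity, \emph{Invent. Math.} 162 (2005).

\bibitem[GC]{GC} S. Gonen Cohen, Actions of lattices in $p$-adic and $S$-arithmetic groups on manifolds, arXiv:2607.00697.

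\bibitem[LSW]{LSW} J. L\'ecureux, M. de la Salle and S. Witzel, Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings, arXiv:2010.07043.

\bibitem[LW]{LW} J. L\'ecureux and S. Witzel, The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings, arXiv:2605.06163.

\bibitem[Le]{Le} F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[LM]{LM} H. Lee and N. Miller, Groups with property (T) and the Zimmer program, arXiv:2612.17293.

\bibitem[MT]{MT} V. Matveev and M. Troyanov, The Binet--Legendre metric in Finsler geometry, \emph{Geom. Topol.} 16 (2012).

\bibitem[Na]{Na} A. Navas, Actions de groupes de Kazhdan sur le cercle, \emph{Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).

\bibitem[Op]{Op} I. Oppenheim, Property (T) for groups acting on affine buildings, arXiv:2410.05716.

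\bibitem[Pa]{Pa} J. Parkinson, Buildings and Hecke algebras, \emph{J. Algebra} 297 (2006).

\bibitem[Sc]{Sc} S. J. Schreiber, On growth rates of subadditive functions for semiflows, \emph{J. Differential Equations} 148 (1998).

\bibitem[TW]{TW} T. Titz Mite and S. Witzel, Non-residually finite $\widetilde C_2$-lattices, arXiv:2509.05054.

\bibitem[Zi]{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
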